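\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\CI}{C^\infty}
\newcommand{\CIc}{C^\infty_{\rm c}}
\newcommand{\XX}{\mathscr X}
\newcommand{\YY}{\mathscr Y}
\newcommand{\OO}{\mathscr O}
\newcommand{\Res}{\mathscr R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\otr}{0-tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\FP}{FP}
\renewcommand{\Re}{\operatorname{Re}}
\let\epsilon=\varepsilon

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title[The Poisson formula via Vasy's method]{The Poisson formula for resonances on asymptotically hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Poisson formula, which expresses the renormalized wave trace as a sum over resonances, for even asymptotically hyperbolic metrics that are of some Gevrey class $\sigma\geq1$ in the normal variable at infinity. Such formulae were previously known for ends of constant curvature or of warped product type. In dimension $n+1$ we also show that the number of resonances of modulus at most $r$ is $O(r^{1+n(\sigma+1)/2})$, and that this is optimal for every $\sigma$. For $\sigma=1$ the Poisson formula gives a matching lower bound for scattering poles whenever a renormalized volume is nonzero. The proofs rest on a version of Vasy's Fredholm theory which is uniform in the Sobolev order.
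\end{abstract}

\maketitle

\section{Introduction}

We use Vasy's method \cite{V1},\cite{V2}, in the form given to it by Zworski \cite{Z}, to prove a Poisson formula on even asymptotically hyperbolic manifolds of variable curvature. A formula of this kind was obtained by Guillop\'e--Zworski \cite{GZ2} for surfaces with hyperbolic ends, by Perry \cite{Pe} and Guillarmou--Naud \cite{GN} for convex co-compact hyperbolic manifolds, and by Borthwick \cite{B} for their compactly supported perturbations. Borthwick--Philipp \cite{BP} proved a relative version for warped product ends. All of these arguments need an exactly solvable model at infinity. For general metrics the wave trace was studied by Joshi--S\'a Barreto \cite{JS}, and the related Krein function by Guillarmou \cite{G3}, but the Poisson formula has remained open -- see \cite[\S6]{Ro} and \cite[\S1]{BP}. For recent work in the Schwarzschild--de Sitter setting see Oltman--Pineau \cite{OP}.

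A global bound on the number of resonances is needed even to state such a formula. For ends of constant curvature, bounds are due to Guillop\'e--Zworski \cite{GZ1}, Cuevas--Vodev \cite{CV} and Borthwick \cite{B}, and for warped product ends to \cite{BP}. J\'ez\'equel \cite{J1} obtained the optimal bound for all real analytic ends by combining Vasy's method with analytic microlocal analysis. Here we find the optimal bound in every Gevrey class, with no condition beyond smoothness in the tangential variables. (Gevrey bounds for Ruelle resonances can be found in \cite{J2}.)

Let $M$ be the interior of a compact connected manifold with boundary, of dimension $n+1\geq2$. We assume that the smooth metric $g$ is even asymptotically hyperbolic: in a collar $[0,1]_y\times\partial M$,
\begin{equation}\label{eq:g}
g=\frac{dy^2+h(y^2)}{y^2},
\end{equation}
where $h(x)$, $0\leq x\leq1$, is a smooth family of metrics on $\partial M$. We extend $y$ smoothly so that $y>1$ off the collar. Our additional hypothesis is that for some $\sigma\geq1$ and $x_0>0$,
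\begin{equation}\label{eq:gev}
\|\partial_x^kh(x)\|_{C^2(\partial M)}\leq C^{k+1}k!^{\sigma},\qquad 0\leq x\leq x_0,\quad k\geq0.
\end{equation}
Analytic ends, warped product ends and ends of constant curvature all satisfy this with $\sigma=1$. In the last two cases $h$ is a polynomial in $x$.

By Mazzeo--Melrose \cite{MM} and Guillarmou \cite{G1}, the resolvent
\[
R(\zeta)=(-\Delta_g-\zeta(n-\zeta))^{-1}:\CIc(M)\to\CI(M)
\]
is meromorphic in $\CC$, and its poles are called resonances. The multiplicity $m(\zeta_0)$ is the dimension of the space of singular parts at $\zeta_0$ of $R(\zeta)f(\zeta)$, where $f$ ranges over polynomials with coefficients in $\CIc(M)$. This is the rank of the residue if $\zeta_0\neq\frac n2$ or if the pole is simple.

As in \cite{G2},\cite{GN},\cite{B}, there is a further contribution from the points $\frac n2-k$, $k=1,2,\dots$. It is given by $d_k:=\dim\ker G_k$, where $G_k$ is the elliptic operator of order $2k$ on $\partial M$ recalled in \S\ref{s:mult}. (For Poincar\'e--Einstein metrics these are the GJMS operators \cite{GrZ}.) We use the parameter $\nu=\zeta-\frac n2$ and define the set of scattering poles, $\Res$, by listing $\nu$ with multiplicity $m(\frac n2+\nu)$, increased by $d_k$ if $\nu=-k$. We put
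\[
\mathcal N(r):=\#\{\nu\in\Res:|\nu|\leq r\},\qquad H:=-\Delta_g-\tfrac{n^2}4 .
\]
For an operator $T$ with a smooth kernel, $\otr T$ is the Hadamard finite part, as $\epsilon\to0$, of the integral of that kernel over the diagonal in $\{y\geq\epsilon\}$.

\begin{thm}\label{t:1}
Suppose that \eqref{eq:g} and \eqref{eq:gev} hold. Then, as distributions on $t>0$,
\begin{equation}\label{eq:poisson}
2\otr\cos(t\sqrt H)=\sum_{\nu\in\Res}e^{\nu t}+W_\partial(t).
\end{equation}
If $n$ is odd then $W_\partial=0$. If $n$ is even then $W_\partial$ is the boundary term \eqref{eq:W}, which depends only on $\partial_x^jh(0)$, $j\leq\frac n2$.
\end{thm}

After pairing with a test function the series converges absolutely, thanks to

\begin{thm}\label{t:2}
Suppose that \eqref{eq:g} and \eqref{eq:gev} hold. Then
\begin{equation}\label{eq:upper}
\mathcal N(r)=O(r^p),\qquad p:=1+\tfrac12n(\sigma+1).
\end{equation}
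For every $n\geq1$ and $\sigma>1$ there exist such a metric and $c>0$ for which, for all large $r$, $R(\zeta)$ has at least $cr^p$ real poles with $|\zeta-\frac n2|\leq r$, counted with multiplicity.
\end{thm}

For $n$ odd let $\mathcal V$ be the renormalized volume, that is, the constant term in the expansion of $\vol_g\{y\geq\epsilon\}$. For $n$ even let $\mathcal V$ be the coefficient of $\log(1/\epsilon)$ in that expansion. The next result extends the lower bounds of \cite{GZ2},\cite{Pe},\cite{B} to ends of variable curvature.

\begin{thm}\label{t:3}
Suppose that \eqref{eq:g} and \eqref{eq:gev} hold with $\sigma=1$ and that $\mathcal V\neq0$. Then for large $r$,
\[
r^{n+1}/C\leq\mathcal N(r)\leq Cr^{n+1}.
\]
If $(-1)^{\lceil n/2\rceil}\mathcal V<0$, the same bounds hold for the number of non-real poles of $R(\zeta)$ with $|\zeta-\frac n2|\leq r$.
\end{thm}

In Vasy's method the outgoing condition is replaced by regularity in $x=y^2$ above a threshold which depends on $\Re\nu$, and resonances become the points at which a Fredholm differential operator $P(\nu)$ fails to be invertible. To treat a disc of radius $r$ we take the Sobolev order to be a large multiple of $r$, and prove a radial estimate which is uniform in that order. The same estimate shows that adding a large potential $4\tau x$ to $H$ removes all resonances from the disc. The operators $H+4\tau x$ then take the place of the solvable model.

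Several ingredients have earlier sources. Spaces depending on $r$ are used in \cite{J1}. Commuting with $\partial_x$ is the red-shift argument of Dafermos--Rodnianski \cite{DR}, applied to resonances by Warnick \cite{Wa}, and our weights are modelled on those of Morrey--Nirenberg \cite{MN}. Comparison with a resonance free finite rank perturbation follows Sj\"ostrand \cite{Sj}. The finite differences in $\tau$ are a Pauli--Villars regularization \cite{PV}.

We define the spaces in \S\ref{s:fam}, where we also state the uniform Fredholm property, Theorem \ref{t:4}. The facts we quote are collected in \S\ref{s:pre}. The radial estimate is proved in \S\ref{s:rad}, and Theorem \ref{t:4} and \eqref{eq:upper} in \S\ref{s:fred}. In \S\ref{s:rel} we prove a relative trace formula, and in \S\ref{s:asy} we deduce Theorem \ref{t:1} by letting $\tau\to\infty$. Theorem \ref{t:3} and the examples for Theorem \ref{t:2} occupy \S\ref{s:low}.

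\section{A uniformly Fredholm family}\label{s:fam}

Let $X$ be $\overline M$ with the smooth structure in which $x=y^2$ defines the boundary. Choose $J\in\CI(X)$, $J>0$, such that $d\vol_{h(x)}=J^2d\vol_{h(0)}$ in the collar, and put
\begin{equation}\label{eq:conj}
P(\nu):=(4x)^{-1}Jx^{-\frac n4-\frac\nu2}(H+\nu^2)x^{\frac n4+\frac\nu2}J^{-1}.
\end{equation}
In the collar,
\begin{equation}\label{eq:P}
\begin{gathered}
P(\nu)=-\partial_xx\partial_x-\nu\partial_x+A(x),\\
A(x):=-\tfrac14J\Delta_{h(x)}J^{-1}+J^{-1}\big(x\partial_x^2J+(1-\tfrac n2)\partial_xJ\big).
\end{gathered}
\end{equation}
Up to the conjugation by $J$ and a factor of $4$, this is the operator of \cite[\S2]{Z} with $\lambda=i\nu$. The operators $A(x)$ are elliptic, symmetric and uniformly bounded from below on $L^2(\partial M,d\vol_{h(0)})$. Their coefficients involve at most two tangential derivatives of $h$. Gevrey functions with values in the Banach algebra $C^2(\partial M)$ are stable under products, $\partial_x$ and composition with analytic functions, so \eqref{eq:gev} gives
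\begin{equation}\label{eq:gevA}
\|\partial_x^kA(x)\|_{H^2\to L^2}\leq C_1^kk!^\sigma,\qquad k\geq1,\quad x\leq x_0 .
\end{equation}

We write $\|\cdot\|$ for the $L^2$ norm with respect to the smooth density $2x^{1+n/2}J^{-2}d\vol_g$ on $X$, which equals $dx\,d\vol_{h(0)}$ in the collar. Let $\Lambda:=1-\Delta_{h(0)}$ and $X_0:=\{x\geq\frac12\}$. Expressions containing $\partial_x$ or $\Lambda$ are integrated over the collar only.

Fix $\chi\in\CIc([0,2);[0,1])$ equal to $1$ on $[0,1]$. For large $r$ and an integer $N$ with $r\leq N\leq r^{3/2}$ we put
\[
\delta:=\delta_0N^{1-\sigma},\qquad\rho:=x+\delta,\qquad\omega:=\theta\delta N^{-1}\chi(x/\delta).
\]
The small constants $\theta,\delta_0$ are chosen in \S\ref{s:rad}. For $u\in\CI(X)$ let
\[
v=v_0:=\rho^{r/2}u,\qquad v_j:=\omega^j\partial_x^jv,
\]
and define $e_j\geq0$ by
\[
e_j^2:=\|x\omega^j\partial_x^{j+2}v\|^2+(r+j)^2\|\omega^j\partial_x^{j+1}v\|^2+r^4\|v_j/\rho\|^2+\|\Lambda v_j\|^2 .
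\]
For $j=0$ we take $\omega^0=1$ and add $\|v\|_{H^2(X_0)}^2$ to the right hand side. The Hilbert spaces $\XX\subset\YY\subset L^2(X)$ are the completions of $\CI(X)$ in the norms
\[
\|u\|_\XX^2:=\sum_{j=0}^Ne_j^2,\qquad\|u\|_\YY^2:=\sum_{j=0}^N\|v_j\|^2 .
\]

\noindent{\bf Motivation:} Applying $\partial_x^N$ to \eqref{eq:P} changes $\nu$ to $\nu+N$. When $N\gg r$, moving $\nu$ by $O(r)$ is therefore a small perturbation at top order. For derivatives of order at most $N$, the bound \eqref{eq:gevA} is that of an analytic function with radius of convergence $\delta$, so this argument is available in $\{x\leq\delta\}$. The rest of $M$ behaves like a compact manifold and should contribute $r^{n+1}\vol_g\{x\geq\delta\}\sim r^p$ states.

\smallskip
From now on $q:=n+2$, and $\mathcal S_q$ denotes the Schatten class.

\begin{thm}\label{t:4}
There exist $\theta,\delta_0,K,C$ such that the following holds for all large $r$, with $N=\lceil Kr\rceil$, and for $|\nu-r|\leq8r$.
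\begin{enumerate}
\item[(a)] $P(\nu):\XX\to\YY$ is bounded and $\|P(\nu)-P(r)\|_{\XX\to\YY}\leq C$. The inclusion $\XX\to\YY$ has $\mathcal S_q$ norm at most $Cr$.
\item[(b)] There is an orthogonal projection $\Pi$ on $\XX$, independent of $\nu$ and of rank at most $Cr^p$, such that
\[
\widetilde P(\nu):=P(\nu)-Z(\nu),\qquad Z(\nu):=(P(\nu)-P(r))\Pi,
\]
is invertible, with $\|\widetilde P(\nu)^{-1}\|_{\YY\to\XX}\leq C$.
\item[(c)] If $\tau\geq Cr^{\sigma+1}$ then $P(\nu)+\tau$ is invertible, with $\|(P(\nu)+\tau)^{-1}\|_{\YY\to\XX}\leq C$.
\end{enumerate}
\end{thm}

\section{Preliminaries}\label{s:pre}

\subsection{Meromorphic continuation and multiplicities}\label{s:mult}

We quote the following from \cite{V2},\cite[Theorems 2 and 3]{Z}. After $P(\nu)$ is extended across $x=0$, it has an inverse $\bar H^s\to\bar H^{s+1}$ which is meromorphic in $\Re\nu>-s-\frac12$. The poles have finite rank and none of them lies in $\Re\nu>\frac n2$.

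Composing with extension and restriction operators gives a meromorphic right inverse of $P(\nu)$ on $\CI(X)$, for $\nu\in\CC$. Near any given point it is also meromorphic on $H^s(X)$ for $s$ large. For $\Re\nu>\frac n2$ the operator $P(\nu)$ is injective on $\CI(X)$, by \eqref{eq:conj} and the positivity of $-\Delta_g$ on $L^2(M)$. Analytic continuation shows that the right inverse is two sided, and we denote it by $P(\nu)^{-1}$.

Write the Taylor series at $x=0$ as $w\sim\sum w_jx^j$ and $A\sim\sum A_jx^j$. The equation $P(\nu)w=f$ becomes
\begin{equation}\label{eq:rec}
-j(j+\nu)w_j+\sum_{i<j}A_{j-1-i}w_i=f_{j-1},\qquad j\geq1 .
\end{equation}
For $\nu$ near $-k$ and $f=0$, the equations with $j<k$ express $w_1,\dots,w_{k-1}$ in terms of $w_0$. The sum in the $k$-th equation then has the form $G_k(\nu)w_0$, and we put $G_k:=G_k(-k)$. Its principal part is a nonzero multiple of $\Delta_{h(0)}^k$, so its cokernel also has dimension $d_k$.

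\begin{lem}\label{l:mult}
Let $\OO$ be the space of germs at $\nu_0$ of holomorphic functions with values in $\CI(X)$, and let $\mathcal K$ be the space of singular parts of $P^{-1}f$, $f\in\OO$. Then $\dim\mathcal K$ is the multiplicity of $\nu_0$ in $\Res$.
\end{lem}

\begin{proof}
Taking singular parts identifies the finite dimensional space $\mathcal K$ with $\OO/P\OO$. By \eqref{eq:conj}, the polynomials $f$ with coefficients in $\CIc(M)$ give a subspace of dimension $m(\frac n2+\nu_0)$.

The singular part depends on finitely many Taylor coefficients of $f$ at $\nu_0$, continuously in some $H^s(X)$. For $l$ large, $x^l\CI(X)$ lies in the $H^s$ closure of $\CIc(M)$, so the subspace above is the image of $x^l\OO$. Its codimension is therefore $\dim\OO/(P\OO+x^l\OO)$.

If $\nu_0$ is not a negative integer, \eqref{eq:rec} can be solved holomorphically for $j\leq l$, and the quotient is trivial. If $\nu_0=-k$ and $l\geq k$, the equations with $j\neq k$ determine $w_j$ for $j\neq0,k$. The remaining one prescribes $-k(k+\nu)w_k+G_k(\nu)w_0$, so the quotient is the cokernel of $G_k$.
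\end{proof}

In particular $\Res\subset\{\Re\nu\leq\frac n2\}$.

\subsection{Determinants}\label{s:det}

If $T(\nu)$ is a holomorphic trace class family and $\det(1+T)\not\equiv0$, then the order of vanishing of $\det(1+T)$ at a point equals the dimension of the space of singular parts of $(1+T)^{-1}f$, $f$ holomorphic. This follows from the Gohberg--Sigal factorization \cite[\S C.4]{DZ}.

For $T\in\mathcal S_q$ the regularized determinant $\det_q(1+T)$ depends only on the nonzero eigenvalues of $T$ and their algebraic multiplicities \cite[Chapter 9]{Si}. For holomorphic families,
\begin{equation}\label{eq:detq}
\partial_\nu\log{\det}_q(1+T)=\tr\big((-T)^{q-1}(1+T)^{-1}\partial_\nu T\big).
\end{equation}

Finally, suppose that $D$ is holomorphic near $|\nu-r|\leq8r$, $D(r)=1$ and $|D|\leq e^{a}$, $a\geq1$. Let $\nu_j$ be its zeros in $|\nu-r|\leq4r$. Jensen's formula and Landau's lemma \cite[\S3.9]{Ti} give
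\begin{equation}\label{eq:landau}
\#\{\nu_j\}\leq Ca,\qquad\Big|\frac{D'(\nu)}{D(\nu)}-\sum_j\frac1{\nu-\nu_j}\Big|\leq\frac{Ca}r\ \text{ for }|\nu-r|\leq2r .
\end{equation}

\section{Radial estimates of high order}\label{s:rad}

Constants in this section are independent of $r$, $N$, $j$ and $\tau$, and a prime denotes $\partial_x$. Let $L:=\rho^{r/2}P(r)\rho^{-r/2}$. In the collar,
\begin{equation}\label{eq:L}
L=-\partial_xx\partial_x-\frac{r\delta}\rho\partial_x+V+A,\qquad V:=\frac{r^2(x+2\delta)}{4\rho^2}+\frac{r\delta}{2\rho^2}\geq\frac{r^2}{4\rho}.
\end{equation}

\begin{lem}\label{l:rad}
For $r$ large, $0\leq j\leq r^{3/2}$, $\tau\geq0$ and $w\in\CIc([0,1)\times\partial M)$,
\[
\|xw''\|+(r+j)\|w'\|+\|(r^2/\rho+\tau)w\|+\|\Lambda w\|\leq C\|(L+\tau-j\partial_x)w\|,
\]
uniformly in $0<\delta\leq1$.
\end{lem}

\begin{proof}
We write the operator as $S+B-b\partial_x$, where
\[
S:=-\partial_xx\partial_x,\qquad B:=A+V+\tau,\qquad b:=j+r\delta/\rho .
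\]
Then $0<b\leq2r^{3/2}$ and $-b/\rho\leq b'\leq0$. For each fixed $x$, as forms on $L^2(\partial M)$,
\begin{equation}\label{eq:B}
B\geq\frac{r^2}{8\rho}+\tau,\qquad\pm B'\leq C\rho^{-1}B,\qquad\pm B''\leq C\rho^{-2}B .
\end{equation}
The first inequality and the ellipticity of $A$ give
\begin{equation}\label{eq:B2}
\|(r^2/\rho+\tau)w\|+\|\Lambda w\|\leq C\|Bw\| .
\end{equation}

We expand $\|Sw+Bw-bw'\|^2$ and integrate the cross terms by parts:
\begin{align*}
2\Re\langle Sw,Bw\rangle&=2\langle xBw',w'\rangle-\langle(xB')'w,w\rangle,\\
-2\Re\langle Sw,bw'\rangle&=\langle(b-xb')w',w'\rangle\geq0,\\
-2\Re\langle Bw,bw'\rangle&=\langle bBw,w\rangle_{L^2(\partial M)}\big|_{x=0}+\langle(bB)'w,w\rangle .
\end{align*}
The boundary term is nonnegative. By \eqref{eq:B} and \eqref{eq:B2}, the terms containing $(xB')'$ and $(bB)'$ are bounded in absolute value by
\[
Cr^{3/2}\langle\rho^{-1}Bw,w\rangle\leq Cr^{-1/2}\|Bw\|^2 .
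\]
Hence for large $r$,
\[
\|(L+\tau-j\partial_x)w\|^2\geq\|Sw\|^2+\tfrac12\|Bw\|^2+\langle(b^2+2xB)w',w'\rangle .
\]
We have $b^2+2xB\geq j^2+r^2\delta^2/\rho^2+r^2x/(4\rho)\geq(r+j)^2/C$ and $xw''=-Sw-w'$. Together with \eqref{eq:B2} this proves the lemma.
\end{proof}

\begin{prop}\label{p:rad}
If $\theta$ and $\delta_0$ are small enough, then for $r$ large, $r\leq N\leq r^{3/2}$ and $\tau\geq0$, the operator $P(r)+\tau:\XX\to\YY$ is invertible, and
\begin{equation}\label{eq:main}
\|u\|_\XX+\tau\|u\|_\YY\leq C_0\|(P(r)+\tau)u\|_\YY .
\end{equation}
\end{prop}

\begin{proof}
Let $u\in\CI(X)$. We claim that for $0\leq j\leq N$, with $C$ independent of $\theta\in(0,\frac14)$,
\begin{equation}\label{eq:ej}
e_j+\tau\|v_j\|\leq C\|\omega^j\partial_x^j(L+\tau)v\|+C\sum_{k=1}^j(2\theta)^ke_{j-k},
\end{equation}
where for $j=0$ the norm on the right is taken over all of $X$.

We begin with $j=0$. On $X_0$, the operator $4x(L+\tau)$ is the conjugate by $(\rho/x)^{r/2}$ of $-\Delta_g+r^2+4\tau x$ plus a fixed first order operator. Since $\log(\rho/x)=O(\delta_0)$ in $C^2(X_0)$, the conjugation changes its action on $w$ by $O(\delta_0)(r\|w\|_{H^1}+r^2\|w\|)$. Thus for $\delta_0$ small and $w$ supported in $X_0$, positivity of $-\Delta_g$ and the elliptic estimate give
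\[
\|w\|_{H^2}+(r^2+\tau)\|w\|\leq C\|(L+\tau)w\| .
\]
Take $\psi\in\CIc([0,1)_x)$ equal to $1$ on $[0,\frac23]$. We apply the last estimate to $(1-\psi)v$ and Lemma \ref{l:rad} to $\psi v$. Mixed derivatives of $\psi v$ on $X_0$ are bounded by interpolation. Since $\|[L,\psi]v\|\leq Ce_0/r$, we obtain \eqref{eq:ej}.

Now let $j\geq1$, so that all terms are supported in $x\leq2\delta$. From \eqref{eq:L},
\begin{equation}\label{eq:leib}
\begin{split}
\omega^j\partial_x^j(L+\tau)v&=\omega^j(L+\tau-j\partial_x)\partial_x^jv\\
&\quad+\sum_{k=1}^j\binom jk\omega^j\big(A^{(k)}+V^{(k)}-r(\delta/\rho)^{(k)}\partial_x\big)\partial_x^{j-k}v .
\end{split}
\end{equation}
Assume that $\delta_0\leq\min(1/C_1,x_0/2)$. For $1\leq k\leq N$, \eqref{eq:gevA} and $k!\leq N^k$ show that $\|A^{(k)}\|_{H^2\to L^2}\leq k!\,\delta^{-k}$. Moreover
\[
|V^{(k)}|\leq C2^kk!\,\delta^{-k}r^2/\rho,\qquad|(\delta/\rho)^{(k)}|\leq k!\,\delta^{-k},\qquad\binom jkk!\,\delta^{-k}\omega^k\leq\theta^k .
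\]
So the $k$-th term of the sum in \eqref{eq:leib} has norm at most $C(2\theta)^ke_{j-k}$.

To commute $\omega^j$ with $\partial_x$ we use $j\leq N$, which gives
\[
|(\omega^j)'|\leq C\theta\omega^{j-1},\qquad x|(\omega^j)''|\leq C\theta^2x\omega^{j-2}+C\theta\omega^{j-1}.
\]
Terms with index $j-2$ are absent when $j=1$. It follows that
\begin{equation}\label{eq:comm}
\|x(v_j''-\omega^j\partial_x^{j+2}v)\|+(r+j)\|v_j'-\omega^j\partial_x^{j+1}v\|\leq C\theta e_{j-1}+C\theta^2e_{j-2}.
\end{equation}
Up to a constant, this also bounds the norm of $(L+\tau-j\partial_x)v_j-\omega^j(L+\tau-j\partial_x)\partial_x^jv$. Lemma \ref{l:rad} with $w=v_j$ now gives \eqref{eq:ej}.

We take $\ell^2$ norms in $j$ in \eqref{eq:ej}. By Young's inequality the last term contributes at most $C\theta\|u\|_\XX$, which is absorbed when $\theta$ is small. That proves \eqref{eq:main} on $\CI(X)$.

By \eqref{eq:leib}, $P(r):\XX\to\YY$ is bounded, so \eqref{eq:main} holds on $\XX$. The range of $P(r)$ contains $\CI(X)$ by \S\ref{s:mult}. Hence $P(r)$ is invertible, and so is $P(r)+\tau$, by the method of continuity.
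\end{proof}

\section{Proof of Theorem \ref{t:4} and of the upper bound}\label{s:fred}

The constants $\theta,\delta_0$ are now fixed. Let $N=\lceil Kr\rceil$, where $K\geq1$ and $r$ is large depending on $K$. In the next two lemmas $C$ does not depend on $K$. We use the weaker norm
\[
\|u\|_*^2:=\|v/\rho\|^2+\delta^{-2}\sum_{j=1}^N\|v_j\|^2_{L^2(x\leq\delta)},
\]
which satisfies $\|u\|_*\leq\delta^{-1}\|u\|_\YY$ and $r^2\|u\|_*\leq C\|u\|_\XX$. By \emph{dyadic intervals} we mean $[a,2a]$ with $a\in2^{\mathbb Z}$ and $\delta/2<a\leq\frac12$. They cover $[\delta,1]$.

\begin{lem}\label{l:pert}
For $|\nu-r|\leq8r$,
\[
\|(P(\nu)-P(r))u\|_\YY\leq CK^{-1}\|u\|_\XX+CKr^2\|u\|_* .
\]
\end{lem}

\begin{proof}
In the collar, $\rho^{r/2}(P(\nu)-P(r))\rho^{-r/2}=(r-\nu)(\partial_x-r/(2\rho))$. On $X_0$ this is a first order operator whose coefficients of orders one and zero are $O(r)$ and $O(r^2)$. By Leibniz's rule, as in \eqref{eq:leib}, it suffices to bound $r\|v\|_{H^1(X_0)}$ and the $\ell^2$ norms over $0\leq j\leq N$ of
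\[
r^2\|v_j/\rho\|\qquad\text{and}\qquad r\|\omega^j\partial_x^{j+1}v\| .
\]

The term $r^2\|v/\rho\|$ is at most $r^2\|u\|_*$. For $j\geq1$, the bound $\omega\leq\delta/N$ gives
\[
r^2\|v_j/\rho\|+r\|\omega^j\partial_x^{j+1}v\|_{L^2(x\geq\delta)}\leq2K^{-1}e_{j-1}.
\]
On $x\leq\delta$ we have $r\omega^j\partial_x^{j+1}v=rN(\theta\delta)^{-1}v_{j+1}$. For $j<N$ these terms contribute at most $CKr^2\|u\|_*$. For $j=N$ we use the factor $r+N$ in the definition of $e_N$:
\[
r\|\omega^N\partial_x^{N+1}v\|\leq K^{-1}e_N .
\]

There remain the first derivatives of $v$ in $x\geq\delta$. On a dyadic interval we use $\|\partial_xv\|\leq C\epsilon\|\partial_x^2v\|+C\epsilon^{-1}\|v\|$ with $\epsilon=a/(Kr)$. This gives
\[
r\|\partial_xv\|\leq CK^{-1}\|x\partial_x^2v\|+CKr^2\|v/\rho\|
\]
on that interval, and we sum the squares. The same interpolation applies on $X_0$.
\end{proof}

\begin{lem}\label{l:codim}
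For $T\geq1$ there is a closed subspace of $\XX$, of codimension at most $C(TN)^{n+1}\delta^{-n/2}$, on which $r^2\|u\|_*\leq CT^{-1}\|u\|_\XX$.
\end{lem}

\begin{proof}
For $0<a\leq1$ let $E_a$ be the spectral projection of $\Lambda$ onto $[0,(TN)^2/a]$. By Weyl's law its rank is at most $C(TN)^na^{-n/2}$. For each fixed $x$,
\[
r^2a^{-1}\|(1-E_a)v_j\|_{L^2(\partial M)}\leq T^{-2}\|\Lambda v_j\|_{L^2(\partial M)} .
\]
We use this with $a=\delta$ on $[0,\delta]$, and with $j=0$ on each dyadic interval. To control the remaining parts of $\|u\|_*$ we impose the following linear conditions, all of which are continuous on $\XX$.

On $[0,\delta]$ we require that $\partial_x^jE_\delta v$ take the same value at the two endpoints for $0\leq j\leq N$, and that the Fourier coefficients of $E_\delta v$ with index $|l|\leq TN$ vanish. These are at most $C(TN)^{n+1}\delta^{-n/2}$ conditions. Since $\omega$ is constant on $[0,\delta]$, Parseval's identity gives there, for all $j\leq N$,
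\[
r^2\delta^{-1}\|E_\delta v_j\|\leq r^2(TN)^{-1}\|\omega^j\partial_x^{j+1}v\|\leq T^{-1}e_j .
\]

On a dyadic interval $[a,2a]$ we require that the cosine coefficients of $E_av$ with index $l\leq TN$ vanish. Then $r^2a^{-1}\|E_av\|\leq T^{-1}r\|\partial_xv\|$ on that interval. The number of conditions is at most $C(TN)^{n+1}a^{-n/2}$, and $\sum_aa^{-n/2}\leq C\delta^{-n/2}$.

On $X_0$ we require $v$ to be orthogonal to the Neumann eigenfunctions with eigenvalues at most $(TN)^2$. There are at most $C(TN)^{n+1}$ of them, and we obtain $r^2\|v\|_{L^2(X_0)}\leq CT^{-1}r\|v\|_{H^1(X_0)}\leq CT^{-1}e_0$.

Adding the squares of these estimates proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:4}]
Fix $K$ so that the coefficient $CK^{-1}$ in Lemma \ref{l:pert} is at most $1/(4C_0)$. The bound on $P(\nu)-P(r)$ in (a) follows from that lemma.

The map $u\mapsto(v_j)_{j=0}^N$ is an isometry from $\YY$ into $L^2(X)^{N+1}$. By \eqref{eq:comm} it is uniformly bounded from $\XX$ to $H^1(X)^{N+1}$. Since $q>\dim X$, the inclusion $H^1(X)\to L^2(X)$ belongs to $\mathcal S_q$. This completes the proof of (a).

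Let $1-\Pi$ be the orthogonal projection onto the subspace of Lemma \ref{l:codim}, with $T$ fixed and large. Then $\Pi$ has rank $O(r^{n+1}\delta^{-n/2})=O(r^p)$, and
\[
\|\widetilde P(\nu)-P(r)\|=\|(P(\nu)-P(r))(1-\Pi)\|\leq1/(2C_0).
\]
Proposition \ref{p:rad} and a Neumann series give (b).

Finally, $r^2\|u\|_*\leq Cr^{\sigma+1}\|u\|_\YY$. When $\tau/r^{\sigma+1}$ is large, Lemma \ref{l:pert} and \eqref{eq:main} therefore give $\|(P(\nu)-P(r))u\|_\YY\leq\frac12\|(P(r)+\tau)u\|_\YY$, and (c) follows.
\end{proof}

\begin{proof}[Proof of \eqref{eq:upper}]
For $|\nu-r|\leq8r$ put
\begin{equation}\label{eq:D}
D(\nu):=\det\big(P(\nu)\widetilde P(\nu)^{-1}\big)=\det\big(1+Z(\nu)\widetilde P(\nu)^{-1}\big).
\end{equation}
Then $D(r)=1$, and $|D|\leq e^{Cr^p}$ by Theorem \ref{t:4}. The meromorphic inverse of $P(\nu):\XX\to\YY$ agrees on $\CI(X)$ with that of \S\ref{s:mult}. As $\CI(X)$ is dense in $\YY$, the two have the same finite dimensional spaces of singular parts. By Lemma \ref{l:mult} and \S\ref{s:det}, the zeros of $D$ are the points of $\Res$ in the disc, with multiplicities. The bound now follows from \eqref{eq:landau}.
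\end{proof}

\section{A relative trace formula}\label{s:rel}

For $\tau\geq0$ let $H_\tau:=H+4\tau x$. Under \eqref{eq:conj} it corresponds to $P(\nu)+\tau$. Put $c_l:=(-1)^l\binom ql$, so that
\begin{equation}\label{eq:cl}
\sum_{l=0}^qc_ll^j=0\quad(0\leq j<q),\qquad\sum_{l=0}^q\frac{c_l}{1+lz}=\prod_{l=1}^q\frac{lz}{1+lz}.
\end{equation}
For $\varphi\in\CIc((0,\infty))$ we define
\begin{equation}\label{eq:f}
\Phi(\nu):=\int\varphi(t)e^{\nu t}dt,\qquad f(z):=2\int\varphi(t)\cos(t\sqrt z)\,dt .
\end{equation}
Integration by parts shows that $\Phi(\nu)=O(\langle\nu\rangle^{-\infty})$ in $\Re\nu\leq n$.

\begin{prop}\label{p:rel}
The operator $\sum_{l=0}^qc_lf(H_{l\tau})$ is of trace class on $L^2(M)$, and as $\tau\to\infty$,
\[
\tr\sum_{l=0}^qc_lf(H_{l\tau})=\sum_{\nu\in\Res}\Phi(\nu)+O(\tau^{-\infty}).
\]
\end{prop}

For $\Re\nu>\frac n2$ let $R_l:=(H_{l\tau}+\nu^2)^{-1}$ on $L^2(M)$. Since $R_l=(1+4l\tau R_0x)^{-1}R_0$, \eqref{eq:cl} gives
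\[
\sum_{l=0}^qc_lR_l=\Big(\prod_{l=1}^q4l\tau R_lx\Big)R_0 .
\]
Let $\mathcal Uu:=(2x)^{-1/2}x^{-n/4}Ju$. This map is unitary from $L^2(M)$ to $L^2(X)$, and $u\mapsto\mathcal U(xu)$ is bounded from $H^1(M,g)$ to $H^1(X)$. Thus $x:H^1(M,g)\to L^2(M)$ is in $\mathcal S_q$, and so are $xR_l$ and, by taking adjoints, $R_lx$. Hence $\sum c_lR_l$ is of trace class and
\[
\Theta_\tau(\nu):=2\nu\tr\sum_{l=0}^qc_lR_l
\]
is holomorphic in $\Re\nu>\frac n2$. On the line $\Re\nu=n$ we have $\|R_l\|_{L^2\to L^2}\leq C$ and $\|R_l\|_{L^2\to H^1}\leq C|\nu|^2$, uniformly in $\tau$. Therefore
\begin{equation}\label{eq:line}
\Big\|\sum_{l=0}^qc_lR_l\Big\|_{\mathcal S_1}\leq C\tau^q|\nu|^{2q},\qquad\Re\nu=n .
\end{equation}

\begin{lem}\label{l:theta}
Let $\tau$ be large and $r:=\tau^{1/(\sigma+2)}$. Let $\nu_j$ be the points of $\Res$ in $|\nu-r|\leq4r$. Then
\[
\Psi_\tau(\nu):=\Theta_\tau(\nu)-\sum_j(\nu-\nu_j)^{-1}
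\]
extends holomorphically to $|\nu-r|\leq2r$, and is $O(\tau^C)$ there, with $C$ independent of $\tau$.
\end{lem}

\begin{proof}
Here a prime denotes $\partial_\nu$. We first express $\Theta_\tau$ as a trace on $\YY$. For $\nu$ near $r$ consider the holomorphic $\mathcal S_q$-valued families
\[
B_0:=4R_0x\ \text{ on }L^2(M),\qquad B_1:=P(\nu)^{-1}\ \text{ on }\YY .
\]
The map $\iota u:=x^{\frac n4+\frac\nu2}J^{-1}u$ from $\YY$ to $L^2(M)$ is bounded and injective, and has dense range. By \eqref{eq:conj}, $\iota B_1=B_0\iota$ on $\CI(X)$, and hence on $\YY$. So $\iota$ intertwines the Riesz projections of $B_1$ and $B_0$ at any nonzero point, and those projections have equal ranks.

It follows that $\prod_l\det_q(1+l\tau B)^{c_l}$ is the same function of $\nu$ for $B=B_0$ and for $B=B_1$. By \eqref{eq:detq} and the first part of \eqref{eq:cl}, its logarithmic derivative is $\tr(FB')$, where
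\[
F:=\sum_lc_ll\tau(1+l\tau B)^{-1}\in\mathcal S_{q/(q-1)},\qquad FB=-\sum_lc_l(1+l\tau B)^{-1}.
\]
We have $B_0'=-2\nu R_0B_0$ and $B_1'=-B_1P'P^{-1}$. Cyclicity of the trace then gives
\begin{equation}\label{eq:thetaY}
\Theta_\tau=\tr_\YY(P'P^{-1}Q),\qquad Q:=1+P\sum_{l=1}^qc_l(P+l\tau)^{-1}=\prod_{l=1}^ql\tau(P+l\tau)^{-1}.
\end{equation}
By parts (a) and (c) of Theorem \ref{t:4}, $Q$ is holomorphic in $|\nu-r|\leq8r$, with trace norm $O(\tau^qr^q)$ on $\YY$.

Next,
\[
P'P^{-1}-\widetilde P'\widetilde P^{-1}=(Z'-\widetilde P'\widetilde P^{-1}Z)P^{-1}
\]
has finite rank, and its trace is $D'/D$, with $D$ given by \eqref{eq:D}. Inserting this in \eqref{eq:thetaY} we find
\[
\Theta_\tau=\frac{D'}D+\tr\big(\widetilde P'\widetilde P^{-1}Q\big)+\tr\Big((Z'-\widetilde P'\widetilde P^{-1}Z)\sum_{l=1}^qc_l(P+l\tau)^{-1}\Big).
\]
The last two terms are holomorphic in $|\nu-r|<8r$. By Cauchy's estimates $\widetilde P'$ and $Z'$ are uniformly bounded in $|\nu-r|\leq2r$. The two terms are therefore $O(\tau^qr^q)$ and $O(r^p)$ there. Applying \eqref{eq:landau} to $D$ finishes the proof.
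\end{proof}

\begin{proof}[Proof of Proposition \ref{p:rel}]
Closing the contour to the left shows that, for $z\geq-n^2/4$ and $\Re\nu_j\leq\frac n2$,
\[
\frac1{2\pi i}\int_{\Re\nu=n}\frac{2\nu\Phi(\nu)}{z+\nu^2}d\nu=f(z),\qquad\frac1{2\pi i}\int_{\Re\nu=n}\frac{\Phi(\nu)}{\nu-\nu_j}d\nu=\Phi(\nu_j).
\]
By \eqref{eq:line}, $\sum c_lf(H_{l\tau})$ is of trace class, and its trace is
\[
\frac1{2\pi i}\int_{\Re\nu=n}\Phi\,\Theta_\tau\,d\nu=\sum_j\Phi(\nu_j)+\frac1{2\pi i}\int_{\Re\nu=n}\Phi\,\Psi_\tau\,d\nu .
\]
In the last integral we replace the part of the line inside $|\nu|\leq r$ by the arc $|\nu|=r$, $\Re\nu\leq n$. On the new contour $|\nu|\geq r=\tau^{1/(\sigma+2)}$. There $\Psi_\tau$ is polynomially bounded in $\tau$ and $|\nu|$, by Lemma \ref{l:theta}, \eqref{eq:line} and \eqref{eq:upper}. The decay of $\Phi$ shows that the integral is $O(\tau^{-\infty})$. By \eqref{eq:upper}, so is the sum of $\Phi(\nu)$ over the remaining points of $\Res$.
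\end{proof}

\section{Asymptotic expansions}\label{s:asy}

We now compute $\otr f(H_\tau)$ for large $\tau$. Let $K_\tau$ be the restriction to the diagonal of the kernel of $f(H_\tau)$ with respect to $d\vol_g$.

\begin{lem}\label{l:ker}
There exist $y_0>0$ and $k\in\CI([-y_0,y_0]\times[0,\infty))$ such that
\[
\int_{\partial M}K_\tau(y,y')\,d\vol_{h(y^2)}(y')=k(y,\tau y^2),\qquad0<y\leq y_0,\quad\tau\geq0 .
\]
The function $k(y,\kappa)$ is even in $y$, and it is $O(\langle\kappa\rangle^{-\infty})$ together with all its derivatives. On $\{y\geq y_0\}$ we have $K_\tau=O(\tau^{-\infty})$.
\end{lem}

\begin{proof}
Suppose that $\supp\varphi\subset(0,T)$. By finite speed of propagation, the value of $K_\tau$ at a point depends only on the metric and the potential in the ball of radius $T$ about that point.

Take normal coordinates $z$ for $h(0)$ centred at $y'$, and write points near $(y,y')$ as $(yY,yZ)$. In the variables $(Y,Z)$ the metric and the potential become
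\begin{equation}\label{eq:resc}
\frac{dY^2+\sum h_{ij}(y^2Y^2,yZ)\,dZ_idZ_j}{Y^2}\qquad\text{and}\qquad4\kappa Y^2,\quad\kappa=\tau y^2 .
\end{equation}
On any fixed hyperbolic ball about $o=(1,0)$, these expressions make sense for small $y$ of either sign. They are smooth in $(y,y',\kappa)$, given a local choice of frames. At $y=0$ the metric is hyperbolic, and changing the sign of $y$ amounts to the reflection $Z\mapsto-Z$.

Using cutoffs, we extend the metric and the positive function $Y^2$ from the hyperbolic ball of radius $T+1$ to a fixed closed manifold. For $|y|\leq y_0$ this gives a smooth family of operators
\[
\mathbf H=-\Delta-\tfrac{n^2}4+4\kappa Y^2\geq c\kappa-\tfrac{n^2}4,\qquad c>0 .
\]
The kernel of $f(\mathbf H)$ at $(o,o)$ is even in $y$. It equals $K_\tau(y,y')$ when $y>0$ and $\kappa=\tau y^2$.

We may cut off $f$ below the spectrum so that it is a Schwartz function. Write $f(\mathbf H)=(\mathbf H+n^2)^{-l}f_l(\mathbf H)(\mathbf H+n^2)^{-l}$ and use the Helffer--Sj\"ostrand formula \cite[\S14.3]{Zb} for $f_l(\mathbf H)$. Differentiation in $(y,y',\kappa)$ produces products of resolvents and differential operators of order at most two. Elliptic estimates then bound each derivative of $f(\mathbf H):H^{-2l}\to H^{2l}$ by a power of $\langle\kappa\rangle$ times a Schwartz seminorm of $f$. In view of the lower bound on $\mathbf H$, we can cut off $f$ further, locally in $\kappa$, so that these seminorms are $O(\langle\kappa\rangle^{-\infty})$. Taking $l$ large and integrating in $y'$ gives $k$.

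The statement for $y\geq y_0$ follows in the same way, using a closed manifold which contains the $T$-neighbourhood of $\{y\geq y_0\}$.
\end{proof}

Let $k_j(\kappa)$ be the Taylor coefficient of $y^{2j}$ in $k(y,\kappa)$. By \eqref{eq:resc} and the proof above, it depends only on $\varphi$ and on $\partial_x^ih(0)$, $i\leq j$.

\begin{proof}[Proof of Theorem \ref{t:1}]
Lemma \ref{l:ker} shows that $\otr f(H_\tau)$ exists for all $\tau\geq0$, and that as $\tau\to\infty$,
\[
\otr f(H_\tau)=\FP_{\epsilon\to0}\int_\epsilon^{y_0}k(y,\tau y^2)\frac{dy}{y^{n+1}}+O(\tau^{-\infty}).
\]
Since $k$ is even in $y$,
\[
k(y,\kappa)=\sum_{2j\leq n}y^{2j}k_j(\kappa)+O(|y|^{n+1}\langle\kappa\rangle^{-1}).
\]
The remainder contributes $O(\tau^{-1/2})$. In the other terms we can replace $y_0$ by $\infty$ with an error $O(\tau^{-\infty})$.

As $\eta\to0$, the integral $\int_\eta^\infty y^{2j-n-1}k_j(y^2)\,dy$ equals $\alpha_j-\beta_j\log\eta+o(1)$ plus a linear combination of negative powers of $\eta$. Rescaling $y$, so that $\eta=\epsilon\sqrt\tau$, we obtain
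\begin{equation}\label{eq:exp}
\otr f(H_\tau)=\sum_{2j\leq n}\tau^{\frac n2-j}\big(\alpha_j-\tfrac12\beta_j\log\tau\big)+O(\tau^{-\frac12}).
\end{equation}

For a trace class operator with a smooth kernel, the trace is the limit of the integrals over $\{y\geq\epsilon\}$, and so equals the $0$-trace. Proposition \ref{p:rel} therefore says that
\begin{equation}\label{eq:lim}
\otr f(H)-\sum_{\nu\in\Res}\Phi(\nu)=-\lim_{\tau\to\infty}\sum_{l=1}^qc_l\otr f(H_{l\tau}),
\end{equation}
and in particular that the limit exists. We substitute \eqref{eq:exp}. Up to $o(1)$, the sum is a constant plus a linear combination of $\log\tau$ and of the functions $\tau^a$, $\tau^a\log\tau$ with $a>0$. As the limit exists, this linear combination vanishes.

For $n$ odd there is no constant term, and \eqref{eq:lim} is \eqref{eq:poisson} with $W_\partial=0$.

For $n$ even we use $\sum_{l\geq1}c_l=-1$. The coefficient of $\log\tau$ is $\frac12\beta_{n/2}=\frac12k_{n/2}(0)$, so $k_{n/2}(0)=0$. The right hand side of \eqref{eq:lim} is then $\alpha_{n/2}$, and \eqref{eq:poisson} holds with
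\begin{equation}\label{eq:W}
\langle W_\partial,\varphi\rangle:=\frac12\int_0^\infty k_{n/2}(\kappa)\frac{d\kappa}\kappa .
\end{equation}
\end{proof}

\section{Lower bounds}\label{s:low}

\subsection{The singularity at $t=0$}

We follow the argument of \cite{GZ2},\cite{B}. The new point is the computation of the boundary term.

\begin{proof}[Proof of Theorem \ref{t:3}]
Fix $\varphi\geq0$, $\varphi\not\equiv0$, and apply Theorem \ref{t:1} to $\varphi_\epsilon(t):=\epsilon^{-1}\varphi(t/\epsilon)$, $\epsilon\leq1$. The functions in \eqref{eq:f} become $\Phi(\epsilon\nu)$ and $f(\epsilon^2z)$. We denote the corresponding function in Lemma \ref{l:ker} by $k^\epsilon$. The same $y_0$ works for all $\epsilon$. Put
\[
F(s):=(2\pi)^{-n-1}\int_{\RR^{n+1}}f(|\xi|^2+s)\,d\xi .
\]
The semiclassical functional calculus \cite[\S14.3]{Zb}, applied to $\epsilon^2\mathbf H$ with parameters $y$, $y'$ and $s=4\epsilon^2\kappa$, gives
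\begin{equation}\label{eq:semi}
k^\epsilon(y,\kappa)=\epsilon^{-n-1}F(s)\vol(\partial M,h(y^2))+\epsilon^{-n}\tilde k_\epsilon(y,s).
\end{equation}
Here $\tilde k_\epsilon$ and its derivatives are $O(\langle s\rangle^{-\infty})$, uniformly in $\epsilon$. (For large $s$ one applies the calculus to $\epsilon^2\mathbf H/s$, with semiclassical parameter $\epsilon/\sqrt s$. On the spectrum of that operator $z\mapsto f(sz)$ has seminorms $O(s^{-\infty})$.) Together with the corresponding expansion on $\{y\geq y_0\}$, this shows that
\begin{equation}\label{eq:semi2}
\otr f(\epsilon^2H)=\epsilon^{-n-1}F(0)\FP_{\eta\to0}\vol_g\{y\geq\eta\}+O(\epsilon^{-n}).
\end{equation}

For $\Re z>0$ and $a=z+\frac{n+1}2$, the beta integral and the Mellin transform of the cosine give
\[
\int_0^\infty s^{z-1}F(s)\,ds=\frac{4\,\Gamma(z)\Gamma(2a)\cos\pi a}{(4\pi)^{\frac{n+1}2}\Gamma(a)}\int\varphi(t)t^{-2a}dt .
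\]
The residue at $z=0$ is $F(0)$. For $n$ odd it is nonzero and has the sign $(-1)^{(n+1)/2}$.

For $n$ even we find that $F(0)=0$, and that $\int_0^\infty F(s)\,ds/s$ is nonzero and has the sign $-(-1)^{n/2}$. We showed in \S\ref{s:asy} that $k^\epsilon_{n/2}(0)=0$. Hence the coefficient of $y^n$ in $\tilde k_\epsilon$ also vanishes at $s=0$. The coefficient of $y^n$ in $\vol(\partial M,h(y^2))$ is $\mathcal V$, so \eqref{eq:W} and \eqref{eq:semi} give
\[
\langle W_\partial,\varphi_\epsilon\rangle=\tfrac12\epsilon^{-n-1}\mathcal V\int_0^\infty F(s)\frac{ds}s+O(\epsilon^{-n}).
\]

In both cases, \eqref{eq:poisson} and \eqref{eq:semi2} yield
\begin{equation}\label{eq:sum}
\sum_{\nu\in\Res}\Phi(\epsilon\nu)=(-1)^{\lceil n/2\rceil}c_\varphi\mathcal V\epsilon^{-n-1}+O(\epsilon^{-n}),\qquad c_\varphi>0 .
\end{equation}
By \eqref{eq:upper} with $\sigma=1$ and the decay of $\Phi$, the terms with $|\nu|>b/\epsilon$, $b\geq1$, contribute at most $Cb^{-1}\epsilon^{-n-1}$. The other terms contribute at most $C\mathcal N(b/\epsilon)$. Fixing $b$ large proves the lower bound.

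If the leading term in \eqref{eq:sum} is negative, we note that $\Phi(\epsilon\nu)>0$ for real $\nu$. The same argument then applies to the non-real points of $\Res$, and those all correspond to poles of $R$.
\end{proof}

\subsection{Optimality of the exponent}

\begin{proof}[End of the proof of Theorem \ref{t:2}]
Let $\sigma>1$, and choose an integer $k_1$ with $k_1^{\sigma-1}\geq4$. Put
\[
k_j:=k_1^j,\qquad\delta_j:=k_j^{1-\sigma},\qquad b_j(x):=\sum_{k_j\leq i<2k_j}(x/\delta_j)^i .
\]
The coefficient of $x^i$ in $\sum_{j\geq1}b_j$ is at most $i^{i(\sigma-1)}\leq C^ii!^{\sigma-1}$. By Borel's theorem for Gevrey classes \cite{Ca}, this is the Taylor series at $0$ of a real function $a$ on $[0,1]$ satisfying $|a^{(i)}|\leq C^{i+1}i!^\sigma$.

Let $(\Sigma,h_0)$ be a closed connected $n$-manifold. On $M=\RR_t\times\Sigma$ take a metric $g=dt^2+\gamma(t)h_0$, where $\gamma>0$ is smooth and even, and
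\[
\gamma=x^{-1}e^{2a(x)},\qquad x=e^{2-2|t|},\qquad|t|\geq1 .
\]
Then \eqref{eq:g} and \eqref{eq:gev} hold with $h=e^{2a}h_0$. Write $\vartheta:=x\partial_x$. On an eigenfunction of $-\Delta_{h_0}$ with eigenvalue $\ell^2$, the equation $P(\nu)w=0$ reads
\begin{equation}\label{eq:ode}
\vartheta(\vartheta+\nu)w=Uw,\qquad U:=\tfrac14\ell^2xe^{-2a}+\tfrac n2\vartheta^2a+\tfrac{n^2}4\big((\vartheta a)^2-\vartheta a\big).
\end{equation}
Denote the coefficient of $x^i$ by $[x^i]$. Then $G_k$ acts on this eigenfunction by the number $\mu:=[x^k](Uw)$, where $w=\sum_{i<k}w_ix^i$ is defined by
\begin{equation}\label{eq:rec2}
w_0=1,\qquad i(i-k)w_i=[x^i](Uw),\quad0<i<k .
\end{equation}
We claim that if $\eta>0$ is small and $j$ is large, then
\begin{equation}\label{eq:pos}
\mu>0\quad\text{for}\quad\tfrac32k_j\leq k<2k_j,\quad\ell^2\leq\eta^2k_j^2/\delta_j .
\end{equation}

Assume this for the moment. By Frobenius's method (a Taylor polynomial followed by a Volterra equation for the remainder), \eqref{eq:ode} has a solution $w(x,\nu)$ which is smooth up to $x=0$ and satisfies $w(0,\nu)=1$. It is real for real $\nu$, and holomorphic in $\nu$ except for at most simple poles at the negative integers. Let $u_\nu(t)$ be the solution on $\RR$ of the separated equation $(H+\nu^2)u=0$ which equals $x^{\frac n4+\frac\nu2}J^{-1}w(x,\nu)$ for $t\geq1$.

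By \eqref{eq:rec}, the residue of $w(x,\nu)$ at $\nu=-k$ is a smooth solution of the form $(\mu/k)x^k+O(x^{k+1})$. It is therefore $(\mu/k)x^kw(x,k)$, and the residue of $u_\nu$ is $(\mu/k)u_k$. For $k>\frac n2$ we have $u_k>0$ everywhere. Indeed, $u_k$ is positive for large $t$, and if it vanished at $t_0$, its restriction to $t>t_0$ would produce an element of $H^1(M,g)$ with negative Dirichlet energy.

Thus $\nu\mapsto u_\nu(0)$ has poles with positive residues at all the points $-k$ allowed in \eqref{eq:pos}. It must vanish between any two consecutive ones. At such a zero $u_\nu$ is odd, so it gives an element of the kernel of $P(\nu)$ on $\CI(X)$. Orthogonal eigenfunctions on $\Sigma$ give independent elements. These values of $\nu$ are not integers, so by Lemma \ref{l:mult} they correspond to poles of $R$, of multiplicity at least $\dim\ker P(\nu)$. By Weyl's law on $\Sigma$ we have found at least
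\[
ck_j(k_j^2/\delta_j)^{n/2}=ck_j^p
\]
real poles with $|\nu|\leq2k_j$. Since $k_{j+1}/k_j$ is constant, the theorem follows.
\end{proof}

\begin{proof}[Proof of \eqref{eq:pos}]
We write $\delta=\delta_j$ and $b=b_j$, and for a power series we put $|F|_\delta:=\sum|F_i|(2\delta)^i$. Let $U^\circ,w^\circ,\mu^\circ$ be defined as above with $a$ replaced by $a^\circ:=\sum_{i<j}b_i$. The coefficient of $x^i$ in $a^\circ$ is at most $(4\delta)^{-i}$. Hence, for $\eta$ small and $j$ large,
\[
|U^\circ|_\delta\leq C(1+\ell^2\delta)\leq\eta k^2 .
\]
From \eqref{eq:rec2},
\[
\max_{i<k}|w_i^\circ|(2\delta)^i\leq\prod_{i=1}^{k-1}\max\Big(1,\frac{\eta k^2}{i(k-i)}\Big)\leq\prod_{i\geq1}\max\Big(1,\frac{2\eta k}i\Big)^2\leq e^{4\eta k},
\]
and so
\begin{equation}\label{eq:mu0}
|\mu^\circ|\leq\delta^{-k}k^2\,2^{-k}e^{4\eta k}.
\end{equation}

The coefficients of $\vartheta w^\circ/w^\circ=\sum_{i\geq1}z_ix^i$ satisfy
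\[
(i-k)z_i=U_i^\circ-\sum_{0<l<i}z_lz_{i-l},\qquad i<k .
\]
Put $z:=\sum_{i\leq k/2}z_ix^i$. For $\eta\leq\frac1{16}$ we have $\frac2k(\eta k^2+(4\eta k)^2)\leq4\eta k$, so induction on the partial sums gives $|z|_\delta\leq4\eta k$. The entire function
\[
W:=\exp\Big(2\sum_{i\leq k/2}z_ix^i/i\Big)
\]
has the same Taylor coefficients as $(w^\circ)^2$ in degrees at most $k/2$. It satisfies $|W|\leq e^{8\eta k}$ for $|x|\leq2\delta$, and $W(\delta)\geq e^{-8\eta k}$.

The expression
\[
w^\circ\vartheta(\vartheta-k)w-w\vartheta(\vartheta-k)w^\circ=(\vartheta-k)(w^\circ\vartheta w-w\vartheta w^\circ)
\]
has no $x^k$ term. Hence $\mu-\mu^\circ=[x^k]((U-U^\circ)ww^\circ)$. We have $w-w^\circ=O(x^{k_j})$ and
\[
U-U^\circ=\tfrac n2\vartheta^2b+a_1\vartheta b+a_0b+O(x^{2k_j}),
\]
where $a_1:=\tfrac{n^2}2\vartheta a^\circ-\tfrac{n^2}4$ and $a_0:=-\tfrac12\ell^2xe^{-2a^\circ}$. Since $k<2k_j$, and so $k-k_j<k/2$, we may replace $ww^\circ$ by $W$. Using $[x^k](F\vartheta b)=[x^k](b(k-\vartheta)F)$ we obtain
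\begin{gather*}
\mu-\mu^\circ=[x^k](bE)=\delta^{-k}\sum_{i\leq k-k_j}E_i\delta^i,\\
E:=\tfrac n2(k-\vartheta)^2W+(k-\vartheta)(a_1W)+a_0W .
\end{gather*}

Now $(k-\vartheta)^2W=((k-2z)^2-2\vartheta z)W$ and $|\vartheta z|_\delta\leq2\eta k^2$. Also $|a_1|_\delta+|\vartheta a_1|_\delta\leq C$ and $|a_0|_\delta\leq C\eta^2k^2$. So for $k\geq1/\eta$,
\[
E=\tfrac n2k^2(1+O(\eta))W\qquad\text{on }|x|\leq2\delta .
\]
Since $k-k_j\geq k/3$, Cauchy's estimates for the tail of the Taylor series of $E$ give
\[
\mu-\mu^\circ\geq\delta^{-k}k^2\big(\tfrac n4e^{-8\eta k}-C2^{-k/3}e^{8\eta k}\big).
\]
If $16\eta<\frac13\log2$ and $j$ is large, this exceeds the right hand side of \eqref{eq:mu0}. That proves \eqref{eq:pos}.
\end{proof}

\end{document}
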